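\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathrm H}
\newcommand{\HB}{\overline{\mathrm H}{}}
\newcommand{\Fl}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
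\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal vanishing of group $L^p$-cohomology]
{Group $L^p$-cohomology of semisimple Lie groups:\\ optimal vanishing,\\ and computation on the flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every semisimple real Lie group and every $p>2$, we determine the first degree in which the continuous $L^p$-cohomology is non-zero. For $p<2$ we determine the last one. For all but finitely many $p$, we compute the reduced $L^p$-cohomology in all degrees: when $p>2$, its Harish-Chandra module is the local cohomology of the complex flag variety along an explicit subvariety. This formula does not extend to unreduced cohomology. Indeed, we show that the fourth $L^p$-cohomology of $\SL_4(\C)$ is non-Hausdorff for all $6<p<8$.

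\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20J06, 22E41, 22E46, 53C35.

\vspace*{2mm}\noindent Keywords and Phrases: $L^p$-cohomology, symmetric space, critical exponent, Harish-Chandra module, flag variety, local cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s1}

Let $G$ be a connected non-compact linear semisimple Lie group of real rank $l$. Let $K$ be a maximal compact subgroup, and let $D$ be the dimension of $X=G/K$. For $p\in(1,\infty)$ we consider the \emph{group $L^p$-cohomology}
$$\HH^k_p=\HH^k_{\rm ct}\bigl(G,L^p(G)\bigr)$$
and its largest Hausdorff quotient $\HB^k_p$, the \emph{reduced} cohomology. These spaces are quasi-isometry invariants \cite[Th.~1.1]{BR1}, and $G$ acts on them through left translations.

Gromov asked whether $\HH^k_p=0$ for $k<l$ \cite[p.~253]{Gr}. When $G$ has a parabolic subgroup whose radical is quasi-isometric to a real hyperbolic space of dimension $d$, Bourdon and R\'emy \cite[Th.~1.4]{BR1} confined the cohomology to the strip
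\begin{equation}\label{strip}
\frac{d-1}{p}<k<\frac{d-1}{p}+D-d+2 .
\end{equation}
After work of L\'opez Neumann in degree $2$ \cite{LN} and of Stern for $p\leqslant2$ \cite{St}, Gromov's question was answered positively by Bader, Bader, Bader and Sauer \cite{BBBS}. The bound $l$ is optimal for large $p$ \cite{BR2}. For $p=2$, on the other hand, the cohomology sits near the degree $D/2$ \cite{Bo}. This leaves the following problem.

\begin{question}
For a given $p$, in which degree does the $L^p$-cohomology of $G$ begin, and what is it?
\end{question}

Answers are available for real hyperbolic spaces \cite{Pa} and, up to finitely many exponents, for complex hyperbolic spaces and for $\SL_3(\R)$ in degree $2$ \cite{BR3}. We treat all groups.

Let $\fg$ be the complexified Lie algebra of $G$, let $\theta$ be the Cartan involution, and let $\Fl$ be the variety of Borel subalgebras of $\fg$. The group $K_\C$ has finitely many orbits on $\Fl$. Fix a Cartan subspace $\fa$, with Weyl group $W$ and half-sum of positive restricted roots $\rho$. Let $\|\cdot\|$ be the norm on $\fa^*$ whose unit ball is the convex hull of $W\rho$.

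Each orbit $Q$ contains a Borel subalgebra $\mathfrak b$ which contains a $\theta$-stable real Cartan subalgebra $\mathfrak t\oplus\fa_Q$, with $\mathfrak t$ compact and $\fa_Q\subset\fa$. Restrict the half-sum of the roots of $\mathfrak b$ to $\fa_Q$, and extend it by zero on the orthogonal complement of $\fa_Q$ in $\fa$. We denote by $\nu_Q$ the dominant $W$-conjugate of the result. It satisfies $\|\nu_Q\|\leqslant1$.

\begin{definition}\label{def}
The \emph{exponent} of $Q$ is $p(Q)=2/(1-\|\nu_Q\|)\in[2,\infty]$. These finitely many numbers are called \emph{critical}. For $p\geqslant2$ we set
$$c(p)=\min\{\codim Q : p(Q)\leqslant p\},\qquad Z_p=\bigcup_{p(Q)<p}Q .$$
\end{definition}

Codimensions are complex. The set $Z_p$ is Zariski closed (Lemma \ref{closed}). Our first result replaces the left-hand side of \eqref{strip}, and Gromov's bound, by the exact value.

\begin{theorem}\label{thm1}
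Let $p>2$, $p'=p/(p-1)$ and $c=c(p)$.
\begin{enumerate}
\item One has $\HH^k_p=0$ for $k<c$, and $\HH^c_p$ is Hausdorff.
\item If $\codim Z_p=c$, in particular if $p$ is not critical, then $\HH^c_p\neq0$. Otherwise $\HH^c_p=0$, and $\HH^{c+1}_p$ is non-Hausdorff, hence non-zero.
\item One has $\HH^k_{p'}=0$ for $k>D-c$, and $\HH^{D-c}_{p'}\neq0$.
\end{enumerate}
\end{theorem}

The second result computes the reduced cohomology in all degrees. We write $\HH^k_Z(\Fl,\OO)$ for the algebraic cohomology of the structure sheaf with supports in $Z$.

\begin{theorem}\label{thm2}
Suppose that $p>2$ is not critical. For every $k$, the $(\fg,K)$-module of $K$-finite vectors of $\HB^k_p$ is isomorphic to $\HH^k_{Z_p}(\Fl,\OO)$. That of $\HB^{D-k}_{p'}$ is its contragredient.
\end{theorem}

By the Beilinson--Bernstein theorem, $\HB^k_p$ is therefore non-zero exactly when the local cohomology sheaf $\mathcal H^k_{Z_p}(\OO)$ is. This happens, for instance, whenever $Z_p$ has an irreducible component of codimension $k$.

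For real hyperbolic spaces, $L^p$-cohomology is Hausdorff for all but finitely many $p$ \cite{Pa}. One might expect the same in general, so that Theorem \ref{thm2} would describe $\HH^k_p$ itself. This is false.

\begin{theorem}\label{thm3}
For $G=\SL_4(\C)$ and every $p\in(6,8)$, the space $\HH^4_p$ is not Hausdorff.
\end{theorem}

For special linear groups, the numbers $p(Q)$ are given by an elementary formula on permutations (Section \ref{s7}). Here is a sample of what follows from it.

\begin{corollary}\label{corSL}
Let $G=\SL_n(\R)$ with $n\geqslant3$.
\begin{enumerate}
\item For $p\in(1,\infty)$, one has $\HH^{n-1}_p\neq0$ if and only if $p>n-1$.
\item For $2<p<2+\frac2{n-2}$, the first degree with $\HH^k_p\neq0$ is $\lfloor n^2/4\rfloor$, and it is the only degree with $\HB^k_p\neq0$.
\end{enumerate}
\end{corollary}

Item (1) was known for $n=3$ and $p\neq\frac43,2,4$ \cite{BR3}. The vanishing range in (2) is about twice the one given by \eqref{strip}.

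Let us describe the method. The $K$-finite $L^p$ forms on $X$ make up a complex of $(\fg,K)$-modules, and we identify it by computing extensions into it. Modules whose matrix coefficients lie in $L^p$ do not distinguish it from the trivial module. Standard modules whose coefficients decay more slowly have no extensions into it at all. The Cousin complex with supports in $Z_p$ has the same two properties, and they characterize it.

The first property is proved by changing the weight one simple root at a time. This is inspired by Franke's work on weighted spaces of automorphic forms \cite{Fr}, and uses the radial component calculus of Harish-Chandra and Casselman--Mili\v ci\'c \cite{CM}. The second is proved by testing on the simple modules of a convolution algebra. For unitary coefficients, reductions to irreducible representations were carried out by other means in \cite{BS,BGGS}. The resolution of the trivial module by standard modules goes back to Zuckerman and Johnson \cite{Jo}.

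Finally we compare with Borel's theorem \cite{Bo}. Put $l_0=\operatorname{rk}\fg-\operatorname{rk}K$. The orbits with $p(Q)=2$ are the closed ones. Their codimension is $(D-l_0)/2$, the largest possible. So for $p$ slightly larger than $2$, the reduced cohomology is concentrated in degree $(D-l_0)/2$, and it is non-zero there even when $\HB^*_2=0$.

\subsection*{Conventions on Lie groups}
Coefficients are complex. Lie algebras other than $\fa$ and $\mathfrak t$ are complexified, and $\fg=\fk\oplus\fs$ is the Cartan decomposition. We write $G=NAK$, and $o$ for the base point of $X$. The closed positive chamber is $\fa^+$, and $a(g)\in\fa^+$ is defined by $g\in Ke^{a(g)}K$. The basis of $\fa$ dual to the simple restricted roots $\alpha$ is $(H_\alpha)$. Thus $\|\nu\|=\max_\alpha\nu(H_\alpha)/\rho(H_\alpha)$ for dominant $\nu$.

The centre of $U(\fg)$ is $\mathcal Z$, and $\Omega$ is the Casimir element. A \emph{Harish-Chandra module} is a $(\fg,K)$-module of finite length; equivalently, it is finitely generated and $\mathcal Z$-finite. Its \emph{coefficients} are its $K$-finite matrix coefficients. Unadorned $\Ext$ groups are taken among all $(\fg,K)$-modules. Right translations and right derivatives on $G$ are denoted by $R$.

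\subsection*{Remarks and Questions}
\textbf{1)} At a critical exponent, Theorem \ref{thm1} applies, but we do not compute the reduced cohomology in degrees above $c(p)$.

\textbf{2)} For $p>2$ we do not determine the \emph{last} degree with $\HH^k_p\neq0$. Theorem \ref{thm2} bounds it from below. Proposition \ref{edge} bounds it from above, and improves the right-hand side of \eqref{strip}. For non-critical $p$, is it the last degree with $\HH^k_{Z_p}(\Fl,\OO)\neq0$?

\subsection*{Organization of the paper}
Sections \ref{s2} and \ref{s3} set up the complexes of forms and the Cousin complex. Sections \ref{s4} and \ref{s5} establish the two properties described above. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s6}. Section \ref{s7} contains the upper bound and the numerical results, including Corollary \ref{corSL}. Theorem \ref{thm3} is proved in Section \ref{s8}.

\section{Complexes of differential forms}\label{s2}

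We recall the de Rham description of $\HH^*_p$, and then introduce weighted $K$-finite versions of it.

Let $\mathcal D^k$ be the Banach space of $L^p$ forms of degree $k$ on $X$ whose differential is $L^p$. Let $\mathcal E^k=\Hom_K(\Lambda^k\fs,L^p(G)^\infty)$ be the Fr\'echet space of smooth forms with all covariant derivatives in $L^p$. By van Est's theorem \cite[Chap.~III]{Gui}, the complex $\mathcal E^*$ computes $\HH^*_p$ as a topological $G$-module.

An operator between homogeneous bundles over $X$ will be called \emph{of finite range} if it is the convolution by a compactly supported distribution on $G$. Choose an even function $m$ on $\R$ with $m(0)=1$ and $\widehat m\in C_c^\infty$. With $\Delta$ the Hodge Laplacian, put $\mathcal R=m(\sqrt\Delta)$ and $\mathcal Q=d^*\,\frac{1-m(\sqrt\Delta)}{\Delta}$. By finite propagation speed, both operators are of finite range. The kernel of $\mathcal R$ is smooth, that of $\mathcal Q$ is integrable, and
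\begin{equation}\label{reg}
1-\mathcal R=d\mathcal Q+\mathcal Qd .
\end{equation}
Hence $\mathcal E^*\subset\mathcal D^*$ is a homotopy equivalence. We will use Poincar\'e duality in the following form.

\begin{lemma}[{\cite[Cor.~14]{Pa}, \cite[\S1.3]{BR3}}]\label{dual}
The spaces $\HB^k_p$ and $\HB^{D-k}_{p'}$ are dual to each other under integration of forms. Moreover $\HH^k_p$ is Hausdorff if and only if $\HH^{D-k+1}_{p'}$ is.
\end{lemma}

Fix $p$. For $\lambda\in\fa^*$, let $L^p_\lambda$ be the space of functions $f$ on $G$ with $e^{-\lambda(a(\cdot))}f\in L^p$. It is stable under left and right convolution by $C_c(G)$. For a finite-dimensional unitary $K$-module $E$, let $F_\lambda(E)$ be the space of smooth, right $K$-finite maps $f:G\to E$ such that
$$f(kg)=k\cdot f(g)\quad(k\in K),\qquad R_uf\in L^p_\lambda\quad(u\in U(\fg)).$$
This is a $(\fg,K)$-module under $R$. We put $F_\infty(E)=\bigcup_\lambda F_\lambda(E)$. A section $\omega$ of the homogeneous bundle with fibre $E$ is identified with the map $g\mapsto(g\cdot\omega)(o)$. Then $G$ acts by $R$, and invariant operators act by left convolution.

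\begin{lemma}\label{leftright}
In the definition of $F_\lambda(E)$, right derivatives may be replaced by left derivatives. Operators of finite range preserve the spaces $F_\lambda$.
\end{lemma}

\begin{proof}
The element $\Delta_G=\Omega-2\Omega_K$ is elliptic on $G$. Using a parametrix for a high power $\Delta_G^j$, any compactly supported distribution can be written as $f_1*\Delta_G^j+f_2$ with $f_1,f_2\in C_c(G)$. So, on either side, it is enough to control the functions $\Delta_G^jf$. Now $\Omega$ acts in the same way on both sides, and $\Omega_K$ acts by a scalar on each of the finitely many $K$-types involved.
\end{proof}

We obtain complexes of $(\fg,K)$-modules $T^*_\lambda=F_\lambda(\Lambda^*\fs^*)$ and $T^*_\infty$. The complex $T^*_0$ is the $K$-finite part of $\mathcal E^*$, and each of its isotypic components is a topological direct summand of $\mathcal E^*$. By Wigner's lemma \cite[I.4]{BW}, the annihilator in $\mathcal Z$ of the trivial module kills $\HH^*(T_0)$.

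\begin{lemma}\label{poincare}
The inclusion of the constants $\C\to T^*_\infty$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $\omega\in T^k_\infty$ be closed, with $k>0$. By the Sobolev inequality, $\omega$ grows at most exponentially. The geodesic contraction to $o$ is $K$-equivariant and does not increase distances. It therefore provides a $K$-finite primitive $\eta$ of at most exponential growth. By \eqref{reg} and Lemma \ref{leftright}, $\mathcal R\eta+\mathcal Q\omega$ is a primitive in $T_\infty^{k-1}$.
\end{proof}

\section{Orbits and standard modules}\label{s3}

This section relates the numbers $p(Q)$ to the decay of coefficients, and derives the properties of the Cousin complex that we need.

\subsection*{Decay of coefficients}
For a Harish-Chandra module $Y$, let $p(Y)\in[2,\infty]$ be the infimum of the $q>2$ such that all coefficients of $Y$ lie in $L^q(G)$. The contragredient satisfies $p(Y^\vee)=p(Y)$. By \cite[\S\S7--8]{CM}, the coefficients lie in $L^q$ if and only if every $\fa$-weight $\mu$ of $Y/\fn Y$ satisfies
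\begin{equation}\label{CM}
\re\mu(H_\alpha)>2\rho(H_\alpha)/q\quad\text{for all simple }\alpha .
\end{equation}
In particular, for $q>2$, they lie in $L^q$ if and only if $q>p(Y)$.

\begin{lemma}\label{exponents}
Let $H=H_\alpha$. Let $\fu$ and $\fv$ be the sums of the positive and of the negative eigenspaces of $\operatorname{ad}H$. Then $\HH_*(\fu,Y)$ is killed by a polynomial in $H$ whose roots have real part $\geqslant2\rho(H)/p(Y)$. The same holds for $\HH_*(\fv,Y)$, with real parts $\leqslant-2\rho(H)/p(Y)$.
\end{lemma}

\begin{proof}
This is standard, see \cite[\S2]{HS}. The quotient $Y/\fu Y$ is a Harish-Chandra module for the Levi factor. By Casselman's subrepresentation theorem, each eigenvalue of $H$ on it is $\mu(H)$ for a weight $\mu$ of $Y/\fn Y$. So \eqref{CM} gives the claim in degree $0$. Since $Y$ is finitely generated over $U(\fn)$, the Artin--Rees lemma shows that $\HH_j(\fu,Y)$ embeds in $\HH_j(\fu,Y/\fu^mY)$ for large $m$. The eigenvalues on $\Lambda^j\fu\otimes Y/\fu^mY$ exceed those on $Y/\fu Y$ by non-negative integers. For $\fv$, use the opposite chamber.
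\end{proof}

\subsection*{Standard modules}
Let $Q$ be an orbit and $\tau$ an irreducible $K_\C$-equivariant connection on $Q$. Let $M(Q,\tau)$ be the module of global sections of the $\mathcal D_\Fl$-module direct image of $\tau$. We use the following published results.

\begin{itemize}
\item[(S1)] Taking global sections is an exact equivalence between quasi-coherent $\mathcal D_\Fl$-modules and $\fg$-modules with trivial infinitesimal character. Each $M(Q,\tau)$ has a unique irreducible submodule $J(Q,\tau)$, whose support is $\overline Q$. Every irreducible $(\fg,K)$-module with trivial infinitesimal character arises in this way \cite{BB}.
\item[(S2)] The inclusion $Q\to\Fl$ is an affine morphism \cite[\S4]{HMSW}.
\item[(S3)] One has $M(Q,\tau)\simeq\Ind_P^G(\sigma\otimes e^{-\nu_Q})$, with normalized induction. Here $P=M_PA_PN_P$ is a standard parabolic subgroup, $\sigma$ is a discrete series representation of $M_P$, and $\nu_Q\in\fa_P^*$. This is the agreement of the Beilinson--Bernstein and Langlands standard modules; see \cite[\S2]{Vo}, or \cite[Th.~4.3]{HMSW} together with \cite[Chap.~XI]{KV}.
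\end{itemize}
For trivial $\tau$ we write $M_Q$ and $J_Q$.

\begin{lemma}\label{orth}
If $p(Y)<p(Q)$, then
$$\Ext^*\bigl(Y,M(Q,\tau)\bigr)=0\quad\text{and}\quad\Ext^*\bigl(M(Q,\tau)^\vee,Y\bigr)=0 .$$
Moreover $p(J(Q,\tau))=p(M(Q,\tau))=p(Q)$.
\end{lemma}

\begin{proof}
Put $\nu=\nu_Q$ and $t=\|\nu\|$. In the first assertion $t>0$. The form $t\rho-\nu$ is a non-negative combination of simple roots, and some simple root $\alpha$ does not occur in it. Then $\langle t\rho-\nu,\alpha\rangle\leqslant0$, so $\langle\nu,\alpha\rangle>0$. Thus $\alpha$ is not a root of $M_P$, and $H=H_\alpha$ lies in $\fa_P$.

By induction in stages, $M(Q,\tau)$ is induced, without normalization, from the maximal parabolic subgroup defined by $H$. On the inducing module, $\fu$ acts trivially and $H$ acts by $(\rho-\nu)(H)=2\rho(H)/p(Q)$. By Lemma \ref{exponents}, this is not an eigenvalue of $H$ on $\HH_*(\fu,Y)$. Shapiro's lemma and the Hochschild--Serre spectral sequence give the first vanishing. The second follows by taking contragredients.

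By (S3) and \cite[Prop.~7.14 and 7.15]{Kn}, the coefficients of $M(Q,\tau)$ are bounded by $e^{-(1-t)\rho(a(g))}$ times a polynomial. So $p(J(Q,\tau))\leqslant p(M(Q,\tau))\leqslant p(Q)$. Equality holds by the first assertion, because $\Hom(J(Q,\tau),M(Q,\tau))\neq0$.
\end{proof}

\subsection*{The Cousin complex}
By (S1) and (S2), $\HH^j_Q(\Fl,\OO)$ equals $M_Q$ for $j=\codim Q$, and vanishes for other $j$. Filtering $\Fl$ by the codimension of the orbits gives a complex $C^*$ with $C^j=\bigoplus_{\codim Q=j}M_Q$; see \cite{Ke}, and \cite{Co} for a recent account. For a closed union $Z$ of orbits, the summands with $Q\subset Z$ form a subcomplex $C^*_Z$, and
\begin{equation}\label{cousin}
\HH^k(C_Z)=\HH^k_Z(\Fl,\OO).
\end{equation}
In particular $C^*$ is a resolution of $\C$.

\begin{lemma}\label{closed}
If $Q'\subset\overline Q$, then $p(Q')\leqslant p(Q)$.
\end{lemma}

\begin{proof}
By (S2), the boundary of $Q$ has pure codimension one in $\overline Q$. So we may assume that $\codim Q'=j+1$, where $j=\codim Q$. At the generic point of $Q'$, the local ring of $\Fl$ is regular of dimension $j+1$, and $\overline Q$ has dimension one. The Hartshorne--Lichtenbaum theorem \cite[Th.~3.1]{Ha} says that $\mathcal H^{j+1}_{\overline Q}(\OO)$ vanishes at this point. Hence the component $M_Q\to M_{Q'}$ of the differential is non-zero. Its image contains $J_{Q'}$, and Lemma \ref{orth} concludes.
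\end{proof}

\begin{corollary}\label{extC}
Let $Y$ be a Harish-Chandra module with $p(Y)<\infty$.
\begin{enumerate}
\item If $Z$ contains all orbits with $p(Q)\leqslant p(Y)$, then the natural map $\Ext^*(Y,C_Z)\to\Ext^*(Y,\C)$ is bijective.
\item One has $\Ext^j(Y,\C)=\Ext^j(\C,Y)=0$ for $j<c(p(Y))$.
\item If $p(Q)\leqslant p$ and $\codim Q=c(p)$, then $\Ext^{c(p)}(J_Q,\C)\neq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Lemma \ref{orth} to the terms of $C^*/C^*_Z$. For (2), take the smallest such $Z$, which is closed by Lemma \ref{closed}. Then $C^*_Z$ starts in degree $c(p(Y))$. Also $\Ext^j(\C,Y)=\Ext^j(Y^\vee,\C)$.

For (3), let $Z$ be the union of the orbits of exponent $\leqslant p$, and let $c=c(p)$. The differential kills $J_Q$, because $C^{c+1}$ has support of smaller dimension. Thus $\Ext^c(J_Q,C_Z)=\Hom(J_Q,\HH^c(C_Z))\neq0$.
\end{proof}

\section{Equivariant homotopies}\label{s4}

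We show that vanishing with coefficients in $L^p(G)$ can be tested on Harish-Chandra modules. In this section $p>2$.

Let $\varphi$ be the spherical function obtained by averaging $nak\mapsto e^{2\rho(\log a)/p}$ over $K$ on the left. It lies in $L^q$ for all $q>p$ \cite[Prop.~7.15]{Kn}. We recall Herz's inequality \cite{He}: if $f\geqslant0$ is bi-$K$-invariant, then
\begin{equation}\label{herz}
\|R(f)\|_{L^p(G)\to L^p(G)}\leqslant\int_Gf\varphi .
\end{equation}
Indeed $R(f)$ factors through $L^p(X)=L^p(NA)$, where right translation by $na$ has norm $e^{2\rho(\log a)/p}$. The same proof applies to $L^p(N'\backslash X)$, for a closed subgroup $N'\subset N$.

Let $Y\neq0$ be a Harish-Chandra module. Since $U(\fg)$ is Noetherian, $Y$ has a projective resolution $P_*$ with $P_j=U(\fg)\otimes_{U(\fk)}E_j$ and $\dim E_j<\infty$. For $Y=\C$ we take $E_j=\Lambda^j\fs$. Let $\mathcal V$ be a closed, right-invariant subspace of a finite sum of copies of $L^p(G)$. The complex $\Hom_K(E_*,\mathcal V^\infty)$ computes the $\Ext$ groups from $Y$ to the module of smooth $K$-finite vectors of $\mathcal V$.

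\begin{proposition}\label{homotopy}
Let $m\geqslant1$. Suppose that $\Ext^j(Y,Y')=0$ for all $j<m$ and all Harish-Chandra modules $Y'$ with $p(Y')\leqslant p$. Then there are continuous maps
$$h:\Hom_K(E_j,\mathcal V^\infty)\to\Hom_K(E_{j-1},\mathcal V^\infty),\qquad j\leqslant m,$$
such that $dh+hd=1$ in degrees $<m$. They are given by matrices over the convolution algebra $\mathsf B$ defined below.
\end{proposition}

\begin{proof}
\emph{Step 1: the algebra.} Let $e$ be the idempotent measure on $K$ which projects onto the $K$-types of $E_0,\dots,E_m$. Put $\mathsf A_1=e*L^1(G,\varphi\,dg)*e$. If $f\in\mathsf A_1$, then $|f|$ is at most a fixed multiple of its own bi-$K$-average. By the functional equation of $\varphi$, the space $\mathsf A_1$ is therefore a Banach algebra, after rescaling its norm. By \eqref{herz} it acts on $\mathcal V$.

Let $\mathsf A\subset\mathsf A_1$ consist of the smooth functions whose two-sided derivatives all lie in $L^1(G,\varphi\,dg)$. Compactly supported functions are dense in this Fr\'echet space, and $\mathsf A*\mathsf A_1*\mathsf A\subset\mathsf A$. Let $\mathsf B$ be the sum of $\mathsf A$ and of the space of compactly supported distributions $u$ with $u=e*u*e$. It is an algebra with unit $e$. It contains $\mathsf A$ as an ideal, it acts on $e\mathcal V^\infty$, and $\mathcal Ze$ is central in it.

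Let $\mathcal J\subset\mathcal Z$ be the annihilator of $Y$. It has finite codimension, so it contains a non-zero polynomial $z_0$ in $\Omega$. On each $K$-type, $z_0$ agrees with an elliptic operator. A parametrix then gives
\begin{equation}\label{param}
e=u*z_0+r,\qquad u\in\mathsf B,\quad r\in e*C_c^\infty(G)*e .
\end{equation}

\emph{Step 2: reduction to a simple module.} The $\mathsf B$-modules $\widetilde P_j=\mathsf B\otimes_KE_j$, $j\leqslant m$, are finitely generated and projective. The differentials of $P_*$ make them a complex, and
$$\Hom_{\mathsf B}(\widetilde P_j,e\mathcal V^\infty)=\Hom_K(E_j,\mathcal V^\infty).$$
If $\widetilde P_*$ is exact in degrees $<m$, then it splits in these degrees and we are done.

Otherwise, let $j<m$ be the first degree with $\HH_j(\widetilde P)\neq0$. The $j$-cycles form a direct summand of $\widetilde P_j$. So $\HH_j(\widetilde P)$ is finitely generated, and it has a simple quotient $S=\mathsf B/\mathfrak m$. Then
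\begin{equation}\label{nonzero}
\HH^j\bigl(\Hom_{\mathsf B}(\widetilde P_*,S)\bigr)=\Hom_{\mathsf B}\bigl(\HH_j(\widetilde P),S\bigr)\neq0 .
\end{equation}
An element of $\mathcal J$ acts on $P_*$ by a null-homotopic map. On $S$ it acts either by zero or bijectively. Hence $\mathcal JS=0$. By \eqref{param}, $r$ acts as the identity on $S$. In particular $e-r\in\mathfrak m$ and $S=\mathsf A/(\mathfrak m\cap\mathsf A)$.

\emph{Step 3: $S$ comes from a Harish-Chandra module.} We claim that $r$ is not in the closure of $\mathfrak m\cap\mathsf A$ in $\mathsf A_1$. Otherwise $\mathfrak m$ would contain $e-b$ for some $b\in\mathsf A$ of norm $<1$. But this element has the inverse $e+b+b^2+b\,(\sum_{i\geqslant1}b^i)\,b$ in $\mathsf B$.

By the Hahn--Banach theorem, there is a function $\psi=O(\varphi)$, $K$-finite on both sides, which annihilates $\mathfrak m\cap\mathsf A$ but not $r$. For $f\in\mathsf A$ put
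$$\iota f(g)=\int_G\psi(gx)f(x)\,dx .$$
This function is smooth and $O(\varphi)$, and $\iota$ intertwines left multiplication by $\mathsf B$ with the action $R$. For $f'\in C_c^\infty(G)$ we have $\int f'\cdot\iota f=\int\psi\cdot(e*f'*e*f)$. So $\iota$ kills $\mathfrak m\cap\mathsf A$. As $\iota r(1)\neq0$, it embeds $S$ in $C^\infty(G)$.

The functions in $\iota S$ are killed by $\mathcal J$, and their left and right $K$-types lie in a fixed finite set. By Harish-Chandra's finiteness theorem, $\iota S$ is finite-dimensional. Thus $Y'=R(U(\fg))\iota S$ is a Harish-Chandra module, and $eY'=\iota S$. Its elements are analytic, so its coefficients are linear combinations of two-sided derivatives of elements of $\iota S$. These derivatives are $O(\varphi)$, by \eqref{param} and its analogue on the left. Hence $p(Y')\leqslant p$. But \eqref{nonzero} says that $\Ext^j(Y,Y')\neq0$, a contradiction.
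\end{proof}

\begin{corollary}\label{slow}
If $p(Q)>p$, then $\Ext^*\bigl(M(Q,\tau)^\vee,F_0(E)\bigr)=0$ for all $\tau$ and $E$.
\end{corollary}

\begin{proof}
By Lemma \ref{orth}, the proposition applies to $M(Q,\tau)^\vee$ for every $m$. Take for $\mathcal V$ the space of left $K$-equivariant maps in $L^p(G;E)$.
\end{proof}

\section{Change of weight}\label{s5}

We now show that a module whose coefficients decay fast enough does not detect the integrability condition.

\begin{proposition}\label{weight}
Let $Y$ be a Harish-Chandra module, and let $\lambda\in\fa^*$ satisfy
\begin{equation}\label{hyp}
\lambda(H_\alpha)>2\rho(H_\alpha)\Bigl(\frac1p-\frac1{p(Y)}\Bigr)\quad\text{for all simple }\alpha .
\end{equation}
Then the map $\Ext^*(Y,T_\lambda)\to\Ext^*(Y,T_\infty)=\Ext^*(Y,\C)$ is bijective.
\end{proposition}

The point is that $F_{\lambda+\alpha}(E)/F_\lambda(E)$ is a parabolically induced module. To see this, fix $\alpha$ and $E$. Let $H=H_\alpha$, let $L$ be its centralizer in $G$, and let $K_L=K\cap L$. Put $\fq=\fl\oplus\fv$, with $\fv$ as in Lemma \ref{exponents}. For $y\in L$, let $a_L(y)\in\fa$ be its Cartan projection in $L$, and set
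$$s(y)=\alpha(a_L(y)),\qquad\delta(y)=|\det\Ad(y)_{|\fv}|^{-1}.$$
Then $s(ye^{tH})=s(y)+t$ and $\delta(ye^{tH})=e^{2t\rho(H)}\delta(y)$. When $s(y)\geqslant0$, we have $a_L(y)=a(y)$ and $\|\Ad(y)_{|\fv}\|\leqslant e^{-s(y)}$.

Multiplication is a diffeomorphism from $K\times_{K_L}\{s>0\}\times_{K_L}K$ onto the open set $\{\alpha(a(g))>0\}$ of $G$. Compare the Jacobians of the Cartan decompositions of $G$ and of $L$. For left $K$-invariant $f\geqslant0$, this gives
\begin{equation}\label{jac}
\int_{\alpha(a(g))\geqslant1}f(g)\,dg\ \asymp\ \int_K\int_{s(y)\geqslant1}f(yk)\,\delta(y)\,dy\,dk .
\end{equation}

\begin{lemma}\label{radial}
Let $(\kappa_i)$ be a basis of $\fk$, and let $\xi\in\fv$. For every smooth, left $K$-equivariant $f:G\to E$, one has on $\{s\geqslant1\}$
$$R_\xi f(y)=b_0(y)f(y)+\sum_ib_i(y)R_{\kappa_i}f(y).$$
The coefficients $b_0,b_i$ do not depend on $f$. They are $O(e^{-s})$, and so are all their right derivatives on $L$.
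\end{lemma}

\begin{proof}
Put $\kappa(\xi)=\xi+\theta\xi\in\fk$, $\xi'=\Ad(y)\xi$ and $\xi''=\Ad(\theta(y)^{-1}y)\xi$. Then $\Ad(y^{-1})\kappa(\xi')=\xi-\xi''+\kappa(\xi'')$. Hence
$$R_{\xi-\xi''}f(y)=\kappa(\xi')\cdot f(y)-R_{\kappa(\xi'')}f(y).$$
The endomorphisms $\xi\mapsto\xi'$ and $\xi\mapsto\xi''$ of $\fv$ have norms at most $e^{-s}$ and $e^{-2s}$. Their right derivatives in $y$ obey the same bounds, up to constants. It remains to invert $\xi\mapsto\xi-\xi''$.
\end{proof}

For $\mu\in\fa^*$, let $V_\mu$ be the space of smooth maps $w:L\to E$ which are left $K_L$-equivariant, right $K_L$-finite, vanish on $\{s\leqslant1\}$, and satisfy
$$e^{-\mu(a_L(\cdot))}R_uw\in L^p(L,\delta\,dy)\qquad(u\in U(\fl)).$$
We regard $V=V_{\lambda+\alpha}/V_\lambda$ as a $(\fq,K_L)$-module, with $\fv$ acting trivially. Let $\Ind$ be the right adjoint of the restriction from $(\fg,K)$ to $(\fq,K_L)$. Since $\fg=\fq+\fk$, the space $\Ind V$ consists of the $K$-finite, $K_L$-equivariant maps $K\to V$ \cite[III.2]{BW}.

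\begin{lemma}\label{induced}
One has $F_{\lambda+\alpha}(E)/F_\lambda(E)\simeq\Ind V$.
\end{lemma}

\begin{proof}
Convolve the indicator function of $\{s\geqslant2\}$ with a bi-$K_L$-invariant bump function. This gives a bi-$K_L$-invariant function $\chi$ on $L$ with bounded right derivatives, equal to $0$ for $s\leqslant1$ and to $1$ for $s\geqslant3$. By \eqref{jac} and $K$-finiteness, $f\mapsto\chi f_{|L}$ maps $F_\mu(E)$ to $V_\mu$.

The weights attached to $\lambda$ and to $\lambda+\alpha$ are comparable where $s$ is bounded. So the resulting map $F_{\lambda+\alpha}/F_\lambda\to V$ is $(\fl,K_L)$-linear. By Lemma \ref{radial} it is also $\fv$-linear. By adjunction we obtain a $(\fg,K)$-map to $\Ind V$. It sends $f$ to $k\mapsto[\chi\,(R_kf)_{|L}]$.

If $f$ is in the kernel, then $f\in L^p_\lambda$ by \eqref{jac}. The kernel is $\fg$-stable, so the same holds for all $R_uf$. Thus $f\in F_\lambda$, and the map is injective.

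Given an element of $\Ind V$, lift it to a $K$-finite, $K_L$-equivariant map $w:K\to V_{\lambda+\alpha}$. Set $f(k_1yk_2)=k_1\cdot w(k_2)(y)$ for $s(y)>0$, and $f=0$ elsewhere. Then $f$ belongs to the space $F'$ of smooth, left equivariant, right $K$-finite maps which vanish on $\{\alpha(a(g))\leqslant1\}$ and satisfy $\mathbf 1_{s>0}(R_kf)_{|L}\in V_{\lambda+\alpha}$ for all $k$.

For $f\in F'$ and $\xi\in\fg$, we have $\mathbf 1_{s>0}(R_\xi f)_{|L}\in V_{\lambda+\alpha}$. This is clear for $\xi\in\fk+\fl$, and it follows from Lemma \ref{radial} for $\xi\in\fv$. Since $R_kR_\xi=R_{\Ad(k)\xi}R_k$, the space $F'$ is $\fg$-stable. By \eqref{jac} it is contained in $L^p_{\lambda+\alpha}$, hence in $F_{\lambda+\alpha}$. This proves surjectivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
For $t\geqslant0$, right translation by $e^{-tH}$ preserves $V_\mu$. It multiplies each defining seminorm by $e^{t(2\rho(H)/p-\mu(H))}$. So if $\re z<\mu(H)-2\rho(H)/p$, then $R_H-z$ is invertible on $V_\mu$, with inverse
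$$\int_0^\infty e^{zt}R_{\exp(-tH)}\,dt .$$
By \eqref{hyp} and Lemma \ref{exponents}, this applies to $\mu=\lambda$ and to $\mu=\lambda+\alpha$, for every eigenvalue $z$ of $H$ on $\HH_*(\fv,Y)$. Thus a polynomial in the central element $H$ kills $\HH_*(\fv,Y)$ and is invertible on $V$. It follows that $\Ext^*_{\fl,K_L}(\HH_*(\fv,Y),V)=0$. The Hochschild--Serre spectral sequence, Shapiro's lemma and Lemma \ref{induced} now give
$$\Ext^*\bigl(Y,F_{\lambda+\alpha}(E)/F_\lambda(E)\bigr)=0 .$$

Condition \eqref{hyp} persists when a simple root is added to $\lambda$. Adding the simple roots in turn, indefinitely, exhausts $F_\infty(E)$. The functor $\Ext^*(Y,\cdot)$ commutes with increasing unions, because the $P_j$ are finitely generated. Hence $\Ext^*(Y,T^k_\infty/T^k_\lambda)=0$ for each $k$. Lemma \ref{poincare} concludes.
\end{proof}

\section{The reduced cohomology and the first non-vanishing degree}\label{s6}

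We combine the three previous sections.

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $Z=Z_p$. We work in the bounded derived category of $(\fg,K)$-modules, where we have morphisms $T_0\to T_\infty\simeq\C$ and $C_Z\to C\simeq\C$. They have the following properties.
\begin{itemize}
\item[(i)] If $p(Y)<p$, both morphisms induce isomorphisms on $\Ext^*(Y,\cdot)$. This is Proposition \ref{weight} with $\lambda=0$, and Corollary \ref{extC}(1).
\item[(ii)] If $p(Q)>p$, then $\Ext^*(M(Q,\tau)^\vee,\cdot)$ vanishes on $T_0$ and on $C_Z$. This is Corollary \ref{slow} and Lemma \ref{orth}, applied to each term.
\end{itemize}
Property (i) applies to every term $Y$ of $C_Z$. Hence $C_Z\to\C$ lifts to a morphism $C_Z\to T_0$. Let $\mathcal K$ be its cone. Since $p$ is not critical, (i) and (ii) give
$$\Ext^*\bigl(M(Q,\tau)^\vee,\mathcal K\bigr)=0\quad\text{for all }(Q,\tau).$$

Suppose that $\mathcal K$ is not acyclic, and let $\HH^j(\mathcal K)$ be its lowest non-zero cohomology module. It has generalized trivial infinitesimal character. So any non-zero vector in it generates a Harish-Chandra module, and $\HH^j(\mathcal K)$ contains an irreducible submodule. By (S1), this submodule is a quotient of some $M(Q,\tau)^\vee$. Then
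$$\Ext^j\bigl(M(Q,\tau)^\vee,\mathcal K\bigr)=\Hom\bigl(M(Q,\tau)^\vee,\HH^j(\mathcal K)\bigr)\neq0,$$
a contradiction. With \eqref{cousin} we obtain $\HH^k(T_0)\simeq\HH^k_Z(\Fl,\OO)$.

This module is admissible. So each isotypic component of $\mathcal E^*$ is a Fr\'echet complex with finite-dimensional cohomology, and its differentials have closed range. The isotypic projections are continuous. Therefore $\HH^k(T_0)$ is the $K$-finite part of $\HB^k_p$. The assertion on $p'$ follows from Lemma \ref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(1). The open orbit has $\nu_Q=\rho$, so $c\geqslant1$. By Corollary \ref{extC}(2), Proposition \ref{homotopy} applies to $Y=\C$ and $m=c$. It gives a $G$-equivariant operator $h$ on $\mathcal E^{\leqslant c}$ with $dh+hd=1$ in degrees $<c$. So $\HH^k_p=0$ for $k<c$. On $\mathcal E^c$, the operator $1-dh$ is a continuous projection whose kernel is $d\mathcal E^{c-1}$. Hence $\HH^c_p$ is Hausdorff, and $1-dh$ identifies it with a closed $G$-invariant space $\mathcal H\subset\mathcal E^c$ of closed forms.

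(2). By (1), $T_0$ has no cohomology in degrees $<c$. So for $p(Y)<p$, Proposition \ref{weight} gives
\begin{equation}\label{bottom}
\Hom\bigl(Y,\HH^c(T_0)\bigr)=\Ext^c(Y,\C).
\end{equation}
If $Z_p$ contains an orbit $Q$ of codimension $c$, take $Y=J_Q$. Corollary \ref{extC}(3) shows that $\HH^c_p\neq0$.

Conversely, suppose that $\HH^c_p\neq0$. Its $K$-finite part $\HH^c(T_0)$ contains an irreducible submodule $Y$. Through $\mathcal H$, this module embeds in $T^c_0$. Its coefficients are then combinations of components of left derivatives of elements of $T_0^c$. They lie in $L^p$, so $p(Y)<p$. By \eqref{bottom} and Corollary \ref{extC}(2), we have $c(p(Y))\leqslant c$. Thus $\codim Z_p=c$.

It remains to exclude that $\HH^c_p=0$ while $\HH^{c+1}_p$ is Hausdorff. In that case the Banach complex $\mathcal D^*$ is exact in degrees $\leqslant c$, and $d\mathcal D^c$ is closed. Exactness in these degrees then persists for all nearby differentials of square zero \cite[Lemma 2.1]{Ta}. The formula $\psi(g^{-1}o)=\rho(a(g))$ defines a Lipschitz function on $X$. So we may use the differential
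$$e^{-\varepsilon\psi}\,d\,e^{\varepsilon\psi}=d+\varepsilon\,d\psi\wedge$$
for small $\varepsilon>0$. It follows that a closed form $\omega\in T^k_{\varepsilon\rho}$, $k\leqslant c$, has a primitive $\eta$ in $L^p_{\varepsilon\rho}$. After projection, $\eta$ is $K$-finite. Then $\mathcal R\eta+\mathcal Q\omega$ is a primitive in $T_{\varepsilon\rho}$. So $T_{\varepsilon\rho}$ is exact in degrees $\leqslant c$.

Now choose $Q$ of codimension $c$ with $p(Q)\leqslant p$. Proposition \ref{weight} applies to $J_Q$ and $\lambda=\varepsilon\rho$, and gives $\Ext^c(J_Q,\C)=0$. This contradicts Corollary \ref{extC}(3).

(3). This follows from (1), (2) and Lemma \ref{dual}.
\end{proof}

\section{The other side of the strip, and numerical values}\label{s7}

We first give a simple bound which is valid for all $p$. We then make Definition \ref{def} explicit for special linear groups.

\subsection*{A bound from the homology of $\fn$}
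Let $\mathcal W_j$ be the set of $\fa$-weights of $\HH_j(\fn,\C)$. By Kostant's theorem \cite{Ko}, each of them is the restriction of $\rho_\fg-w\rho_\fg$, for an element $w$ of length $j$ in the Weyl group of $\fg$. Write $\mu\leqslant\mu'$ if $\mu(H_\alpha)\leqslant\mu'(H_\alpha)$ for all $\alpha$, and put
\begin{align*}
j_-(p)&=\min\{j:\mu\geqslant2\rho/p\text{ for some }\mu\in\mathcal W_j\},\\
j_+(p)&=\max\{j:\mu\leqslant2\rho/p\text{ for some }\mu\in\mathcal W_j\}.
\end{align*}
The next proof uses Pansu's contracting flows \cite{Pa}, after passing to the cohomology of $\fn$ in the manner of Rumin \cite{Ru}. The flow is allowed to depend on the weight.

\begin{proposition}\label{edge}
Let $p\in(1,\infty)$. Then $\HH^k_p=0$ for $k>j_+(p)+l$ and for $k<j_-(p)$. Moreover $\HH^k_p$ is Hausdorff for $k=j_-(p)$.
\end{proposition}

\begin{proof}
Identify $X$ with $NA$. Then $\mathcal E^*$ is the Chevalley--Eilenberg complex of $\fa\oplus\fn$, with coefficients in the space $V$ of functions on $NA$ whose right derivatives are all $L^p$. Filter it by the $\fa$-weights of $\Lambda^*\fn^*$. The filtration is finite, and the action of $\fn$ on $V$ disappears in the graded complex. So there is a spectral sequence converging to $\HH^*_p$ whose first term is a sum of spaces
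$$\HH^i(\fa,V\otimes\C_{-\mu}),\qquad\mu\in\mathcal W_j,\quad0\leqslant i\leqslant l,$$
placed in degree $i+j$.

For $t\geqslant0$, $\Ad(e^{-tH_\alpha})$ is bounded on $\fa\oplus\fn$. Hence right translation by $e^{tH_\alpha}$ is $O(e^{2t\rho(H_\alpha)/p})$ in each Sobolev norm of $V$. If $\mu(H_\alpha)>2\rho(H_\alpha)/p$ for some $\alpha$, then $H_\alpha$ acts invertibly on $V\otimes\C_{-\mu}$, and the corresponding spaces vanish. This proves the first claim.

Poincar\'e duality for $\fn$ gives $\mathcal W_{D-l-j}=2\rho-\mathcal W_j$. So $j_+(p')+l=D-j_-(p)$, and the other claims follow from Lemma \ref{dual}.
\end{proof}

In the situation of \eqref{strip}, some $H_\alpha$ has only the eigenvalues $0$ and $1$ on $\fn$, the latter with multiplicity $d-1$. Therefore $j_+(p)+l\leqslant\frac{d-1}p+D-d+1$. For any $G$, we have $j_+(p)=0$ as soon as $p>\max_\alpha2\rho(H_\alpha)$. This makes explicit the vanishing above the rank in \cite{BR2}. Finally, a weight in $\mathcal W_j$ involves at most $j$ simple roots. So $j_-(p)\geqslant l$, which recovers the answer of \cite{BBBS} to Gromov's question. Theorem \ref{thm1}, applied at non-critical exponents, then shows that $c(p)\geqslant l$ for all $p$.

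\subsection*{Special linear groups}
For $G=\SL_n(\C)$, the variety $\Fl$ consists of pairs $(F,F')$ of complete flags. The orbits $Q_w$ are indexed by the permutations $w$, so that $\codim Q_w$ is the number $\ell(w)$ of inversions. For $G=\SL_n(\R)$, each orbit determines an involution $w$, such that $\theta$ acts as $-w$ on the Cartan subalgebra. All involutions occur. The codimension is $(\ell(w)+m)/2$, where $m$ is the number of $2$-cycles of $w$.

In both cases $\nu_Q$ is conjugate to $(\rho+w\rho)/2$. Its norm is computed from the partial sums of its sorted coordinates, and we find
\begin{equation}\label{perm}
p(Q_w)=\max_I\ \frac{2|I|\,(n-|I|)}{\sum_{i\in I}\bigl(i+w(i)\bigr)-|I|\,(|I|+1)} .
\end{equation}
Here $I$ runs over the non-empty proper subsets of $\{1,\dots,n\}$.

\begin{proof}[Proof of Corollary \ref{corSL}]
(1). The transposition $(1\,n)$ has codimension $n-1=l$ and exponent $n-1$. So $\HH^{n-1}_p\neq0$ for $p>n-1$, by Theorem \ref{thm1}.

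A weight in $\mathcal W_{n-1}$ which involves all simple roots comes from a Coxeter element. One of its coordinates is then equal to $1$. Since $2\rho(H_\alpha)\geqslant n-1$ for all $\alpha$, we get $j_-(p)\geqslant n$ for $p<n-1$. Hence $\HH^{n-1}_p=0$ for these $p$.

By Theorem \ref{thm1}, no orbit of codimension $n-1$ can therefore have exponent $<n-1$. The same theorem now gives the vanishing at $p=n-1$ when $n\geqslant4$. For $n=3$, the space $\HH^2_2$ is Hausdorff by Proposition \ref{edge}, and $\HB^2_2=0$ by \cite{Bo}.

(2). If $w$ is not the longest permutation, then $i+w(i)\leqslant n$ for some $i$. So \eqref{perm} gives $p(Q_w)\geqslant2(n-1)/(n-2)$. In the stated range, $Z_p$ is thus the union of the closed orbits, whose codimension is $\lfloor n^2/4\rfloor$. Apply Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

The table below lists the numbers $p_k=\min\{p(Q):\codim Q\leqslant k\}$ obtained from \eqref{perm}. For these groups and $p>2$, the first non-vanishing degree is $k$ exactly when $p_k<p\leqslant p_{k-1}$.

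\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|}
\hline
$k$&1&2&3&4&5&6&7&8&9\\ \hline\hline
$\SL_3(\R)$&$\infty$&2&&&&&&&\\ \hline
$\SL_4(\R)$&$\infty$&$\infty$&3&2&&&&&\\ \hline
$\SL_5(\R)$&$\infty$&$\infty$&$\infty$&4&3&2&&&\\ \hline
$\SL_6(\R)$&$\infty$&$\infty$&$\infty$&$\infty$&5&4&3&$5/2$&2\\ \hline
$\SL_3(\C)$&$\infty$&4&2&&&&&&\\ \hline
$\SL_4(\C)$&$\infty$&$\infty$&6&4&3&2&&&\\ \hline
\end{tabular}
\end{center}

For instance, for $\SL_6(\R)$ and $2<p\leqslant5/2$, the cohomology vanishes up to degree $8$ and not in degree $9$. Both \eqref{strip} and Gromov's bound stop at degree $4$.

\begin{example}\label{SL4}
Let $G=\SL_4(\C)$. In one-line notation, the permutations of finite exponent are the following.
\begin{center}
\begin{tabular}{c|l}
$p(Q_w)$&$w$\\ \hline
2&4321\\
3&3421, 4231, 4312\\
4&3412\\
6&2341, 2431, 3241, 4123, 4132, 4213\\
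8&2413, 3142
\end{tabular}
\end{center}
Let $S_i\subset\Fl$ be the set of pairs of flags with $F_i=F'_i$. Then $S_1$ and $S_3$ are the closures of $Q_{2341}$ and $Q_{4123}$, in some order, and have codimension $3$. The set $S_2$ is the closure of $Q_{3412}$, and has codimension $4$. The pairwise intersections have codimension $5$.

For $4<p<6$ we get $Z_p=S_2\cup(S_1\cap S_3)$. So $\HB^4_p$ and $\HB^5_p$ are both non-zero. For $6<p<8$ we get $Z_p=S_1\cup S_2\cup S_3$.
\end{example}

\section{Non-Hausdorff cohomology on an interval}\label{s8}

We prove Theorem \ref{thm3}. Throughout, $G=\SL_4(\C)$ and $6<p<8$, so that $c(p)=3$. We will see that the Fourier spectrum of $\HH^3_p$ along an abelian subgroup lies in a cone, and that this is incompatible with a closed range. The use of random signs was suggested by the counterexamples for Bergman projections in \cite{BBGR}.

Let $N'\simeq M_2(\C)$ be the group of block matrices $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$, and let $L$ be the block diagonal subgroup. Then $X=N'\times X_L$ with $X_L=L\cdot o$. We give $X_L=N'\backslash X$ the quotient measure. The characters of $N'$ are indexed by matrices $\eta\in M_2(\C)$, which we call \emph{frequencies}. In the holomorphic factor of $\fg=\mathfrak{sl}_4\oplus\mathfrak{sl}_4$, consider
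$$\square=E_{13}E_{24}-E_{14}E_{23}\in U(\fn').$$
It acts on the character $\eta$ by a fixed non-zero multiple of $\det\eta$.

Take $h$ and $\mathcal H\simeq\HH^3_p$ from the proof of Theorem \ref{thm1}, and put $\Pi=(1-dh)\mathcal R$ on $3$-forms. This operator is $G$-equivariant, and its kernel has entries in $\mathsf A$. By \eqref{herz}, the integral defining it converges absolutely, and is bounded both on $L^p(X)$ and on $L^p(N'\backslash X)$. It maps closed $L^p$ forms on $X$ to $\mathcal H$.

\begin{lemma}\label{cone}
The element $\square$ kills the $K$-finite vectors of $\mathcal H$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm2}, Example \ref{SL4} and the Mayer--Vietoris sequence, these vectors form the module $\HH^3_{S_1}(\Fl,\OO)\oplus\HH^3_{S_3}(\Fl,\OO)$. Each summand is the local cohomology along the diagonal of a product of two projective spaces. On a projective space, $E_{ij}$ acts as $-x_j\partial_i$, or as $x_i\partial_j$ in the dual case. In both cases $\square$ acts as zero.
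\end{proof}

\begin{lemma}\label{wave}
There exist a unitary representation $\pi$ of $N'$, and a non-zero smooth closed $3$-form $\Psi$ on $X$ with values in the space of $\pi$, such that:
\begin{enumerate}
\item $n^*\Psi=\pi(n)\Psi$ for $n\in N'$, and $|\Psi|\in L^p(X_L)$;
\item $\Pi\Psi=\Psi$;
\item the frequencies of $\Psi$ lie in a compact set $\Sigma\subset\{\det=0\}$, and the derivative of $\det$ in some fixed direction $\eta_1$ does not vanish on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the unitary representation of $G$ on the square-integrable $(3,0)$-forms on $\mathbf P^3(\C)$. These are the functions on $\C^4\setminus\{0\}$ with $v(zx)=z^{-4}v(x)$. Let $Y$ be its Harish-Chandra module. It is induced, without normalization, from $\Lambda^3\fn_1^{1,0}$, where $\fn_1$ is the abelian nilradical of the stabilizer of a line. The Levi factor has an invariant vector in $\Lambda^3\fn_1^*\otimes\Lambda^3\fn_1^{1,0}$. Its centre acts non-trivially on $\Lambda^j\fn_1^*\otimes\Lambda^3\fn_1^{1,0}$ for $j\neq3$. So Shapiro's lemma gives $\HH^3(\fg,K;Y)\neq0$. Since $\pi$ is unitary, the differential of $\Hom_K(\Lambda^*\fs,Y)$ is zero \cite[II.3.1]{BW}. A non-zero element of degree $3$ defines a closed, $G$-equivariant form $\Phi$ with values in $\pi$.

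For $a=(a_1,\dots,a_4)\in\fa$, put $b(a)=a_1+a_2-a_3-a_4$. Then
$$2\rho(a)=4(a_1-a_4)+2b(a).$$
Fix $\varepsilon>0$ with $p(1-\varepsilon)>6$. Using $|x|^4\geqslant|x_1x_2|^\varepsilon|x_3x_4|^{2-\varepsilon}$, we get for $v,v'\in Y$
\begin{equation}\label{decay}
|\langle\pi(e^a)v,v'\rangle|\leqslant C\int_{S^7}|e^{-a}x|^{-4}\,dx\leqslant C'e^{-(1-\varepsilon)b(a)} .
\end{equation}
On $\fa^+$ we have $2\rho\leqslant6b$. So the coefficients of $Y$ lie in $L^p$. Moreover $e^{b(a(g))}=\|\Lambda^2g\|^2$. Hence, for $n\in N'$,
\begin{equation}\label{decayN}
|\langle\pi(n)v,v'\rangle|\leqslant C\max\bigl(1,|n_{14}|,|\det n|\bigr)^{-2(1-\varepsilon)},
\end{equation}
where $n_{14}$ is the upper right entry and $\det n$ is the determinant of the $2\times2$ block.

As in Lemma \ref{cone}, $\square$ kills $Y$. So the spectrum of $\pi_{|N'}$ lies in $\{\det=0\}$. By \eqref{decayN}, the support of the spectral measure of $\Phi(o)$ contains some $\eta_0\neq0$. Choose a Schwartz function $f$ on $N'$ such that $\pi(f)$ is a smooth spectral cut-off to a small neighbourhood of $\eta_0$. Put $\Psi=\pi(f)\Phi$. This form is non-zero, closed and $N'$-equivariant. It satisfies (3), because the differential of $\det$ does not vanish at $\eta_0$.

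Let us check the integrability. Let $y=ke^{-a}$, with $k\in K\cap L$, $a_1\geqslant a_2$ and $a_3\geqslant a_4$. Then $|\Psi(y\cdot o)|^2$ is a finite sum of integrals
$$\int_{N'}(f^**f)(n)\,\langle\pi(y^{-1}ny)v,v\rangle\,dn,\qquad v\in Y.$$
Conjugation by $e^a$ multiplies $n_{14}$ by $e^{a_1-a_4}$, and $\det n$ by $e^{b(a)}$. The functions $|n_{14}|^{-2(1-\varepsilon)}$ and $|\det n|^{-2(1-\varepsilon)}$ are integrable against Schwartz functions on $M_2(\C)$. So \eqref{decayN} gives
$$|\Psi(y\cdot o)|\leqslant Ce^{-(1-\varepsilon)M(a)},\qquad M(a)=\max\bigl(0,\,a_1-a_4,\,b(a)\bigr).$$
In these coordinates the measure of $X_L$ has density $O(e^{2\rho(a)})$. If $M(a)>0$, then $2\rho(a)\leqslant6M(a)<p(1-\varepsilon)M(a)$. If $M(a)=0$ and $a\neq0$, then $2\rho(a)<0$. Thus the homogeneous function $2\rho-p(1-\varepsilon)M$ is negative on our cone minus the origin. This proves (1).

Finally, for $v\in Y$ the scalar form $\Phi_v=\langle\Phi,v\rangle$ lies in $\mathcal E^3$, and $\Phi_v-\Pi\Phi_v=d(\mathcal Q+h\mathcal R)\Phi_v$. The map $v\mapsto(\mathcal Q+h\mathcal R)\Phi_v$ is equivariant. So it comes from an element of $\Hom_K(\Lambda^2\fs,Y)$, whose differential is zero. Hence $\Pi\Phi_v=\Phi_v$. Integrating translates against $f$ gives $\Pi\langle\Psi,v\rangle=\langle\Psi,v\rangle$ for all $v\in Y$. This is (2).
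\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $\HH^4_p$ is Hausdorff. Then every $\omega\in\mathcal D^3$ lies within distance $C\|d\omega\|_p$ of a closed form. Let $\Theta$ be an $L^{p'}$ form of degree $3$ whose frequencies lie in a compact subset of $\{\det\neq0\}$. Division of the Fourier transform shows that $\Theta=\square^*\Theta'$, for an $N'$-smooth $L^{p'}$ form $\Theta'$. So $\Theta$ is orthogonal to $\mathcal H$, by Lemma \ref{cone}. Therefore
\begin{equation}\label{test}
|\langle\Pi\omega,\Theta\rangle|\leqslant C\,\|d\omega\|_p\,\|\Theta\|_{p'},
\end{equation}
with $C$ independent of $\omega$ and $\Theta$.

This inequality extends to forms with values in a Hilbert space. Indeed, let $\omega_i$ and $\Theta_i$ be their coordinates in an orthonormal basis. Apply \eqref{test} to finite sums $\sum\epsilon_i\omega_i$ and $\sum\epsilon_i\Theta_i$, average over the signs $\epsilon_i$, and use the inequalities of H\"older and Khinchine.

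Let $u\neq0$ be a Schwartz function on $N'$ whose frequencies lie in a small compact neighbourhood of $\eta_1$. Put $u_t(n)=u(n/t)$. For $\chi,\chi_0\in C_c^\infty(X_L)$, consider
$$\omega=u_t\,\chi\,\Psi,\qquad\Theta=u_t\,\chi_0\,\Psi .$$
The frequencies of $\Theta$ have the form $\eta+\eta'/t$, with $\eta\in\Sigma$ and $\eta'$ near $\eta_1$. By Lemma \ref{wave}(3), they avoid $\{\det=0\}$ for large $t$. So \eqref{test} applies. Since $\dim N'=8$, we have as $t\to\infty$
\begin{align*}
t^{-8/p}\|d\omega\|_p&\to\|u\|_p\,\|d\chi\wedge\Psi\|_{L^p(X_L)},\\
t^{-8/p'}\|\Theta\|_{p'}&=\|u\|_{p'}\,\|\chi_0\Psi\|_{L^{p'}(X_L)},\\
t^{-8}\langle\Pi\omega,\Theta\rangle&\to\|u\|_2^2\int_{X_L}\langle\Pi(\chi\Psi),\chi_0\Psi\rangle .
\end{align*}
For the last line, write $\Pi$ as an integral operator and use $N'$-equivariance. The only factor depending on $t$ is $t^{-8}\int u_t(n+n')\overline{u_t(n)}\,dn$. It is bounded and tends to $\|u\|_2^2$, so dominated convergence applies. We obtain
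$$\Bigl|\int_{X_L}\langle\Pi(\chi\Psi),\chi_0\Psi\rangle\Bigr|\leqslant C'\,\|d\chi\wedge\Psi\|_{L^p(X_L)},$$
with $C'$ independent of $\chi$.

Now let $\chi$ increase to $1$ through cut-off functions with uniformly bounded gradients, equal to $1$ on larger and larger balls. By Lemma \ref{wave}(1), the right-hand side tends to $0$. By Lemma \ref{wave}(2), the left-hand side tends to $\bigl|\int_{X_L}\chi_0|\Psi|^2\bigr|$. As $\chi_0$ is arbitrary, $\Psi=0$, a contradiction.
\end{proof}

\begin{thebibliography}{HMSW87}

\bibitem[BBBS26]{BBBS}
Sa.~Bader, Sh.~Bader, U.~Bader and R.~Sauer:
Fixed point properties and cohomology of Banach representations of arithmetic groups.
arXiv:2609.24951.

\bibitem[BGGS26]{BGGS}
U.~Bader, M.~Glasner, Y.~Gorfine and R.~Sauer:
On the unitary cohomology of semisimple groups.
arXiv:2609.08652.

\bibitem[BS23]{BS}
U.~Bader and R.~Sauer:
Higher Kazhdan property and unitary cohomology of arithmetic groups.
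Preprint, 2023.

\bibitem[BB81]{BB}
A.~Beilinson and J.~Bernstein:
Localisation de $\fg$-modules.
{\em C. R. Acad. Sci. Paris}, 292:15--18, 1981.

\bibitem[BBGR04]{BBGR}
D.~B\'ekoll\'e, A.~Bonami, G.~Garrig\'os and F.~Ricci:
Littlewood--Paley decompositions related to symmetric cones and Bergman projections in tube domains.
{\em Proc. London Math. Soc.}, 89:317--360, 2004.

\bibitem[Bor85]{Bo}
A.~Borel:
The $L^2$-cohomology of negatively curved Riemannian symmetric spaces.
{\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 10:95--105, 1985.

\bibitem[BW00]{BW}
A.~Borel and N.~Wallach:
{\em Continuous cohomology, discrete subgroups, and representations of reductive groups}. Second edition.
Amer. Math. Soc., 2000.

\bibitem[BR18]{BR1}
M.~Bourdon and B.~R\'emy:
Quasi-isometric invariance of continuous group $L^p$-cohomology, and first applications to vanishings.
arXiv:1803.09284.

\bibitem[BR21]{BR2}
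M.~Bourdon and B.~R\'emy:
Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups.
arXiv:2109.07579.

\bibitem[BR23]{BR3}
M.~Bourdon and B.~R\'emy:
De Rham $L^p$-cohomology for higher rank spaces and groups: critical exponents and rigidity.
arXiv:2312.14025.

\bibitem[CM82]{CM}
W.~Casselman and D.~Mili\v ci\'c:
Asymptotic behavior of matrix coefficients of admissible representations.
{\em Duke Math. J.}, 49:869--930, 1982.

\bibitem[Coo26]{Co}
J.~A. Cook:
Computing the Cousin--Zuckerman resolution and the Lusztig--Vogan bijection.
arXiv:2604.19554.

\bibitem[Fra98]{Fr}
J.~Franke:
Harmonic analysis in weighted $L_2$-spaces.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 31:181--279, 1998.

\bibitem[Gro93]{Gr}
M.~Gromov:
Asymptotic invariants of infinite groups.
In {\em Geometric group theory, Vol.~2}. Cambridge Univ. Press, 1993.

\bibitem[Gui80]{Gui}
A.~Guichardet:
{\em Cohomologie des groupes topologiques et des alg\`ebres de Lie}.
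CEDIC/Nathan, 1980.

\bibitem[Har68]{Ha}
R.~Hartshorne:
Cohomological dimension of algebraic varieties.
{\em Ann. of Math.}, 88:403--450, 1968.

\bibitem[HMSW87]{HMSW}
H.~Hecht, D.~Mili\v ci\'c, W.~Schmid and J.~A. Wolf:
Localization and standard modules for real semisimple Lie groups I: The duality theorem.
{\em Invent. Math.}, 90:297--332, 1987.

\bibitem[HS83]{HS}
H.~Hecht and W.~Schmid:
Characters, asymptotics and $\fn$-homology of Harish-Chandra modules.
{\em Acta Math.}, 151:49--151, 1983.

\bibitem[Her70]{He}
C.~Herz:
Sur le ph\'enom\`ene de Kunze--Stein.
{\em C. R. Acad. Sci. Paris}, 271:491--493, 1970.

\bibitem[Joh84]{Jo}
J.~F. Johnson:
Lie algebra cohomology and the resolution of certain Harish-Chandra modules.
{\em Math. Ann.}, 267:377--393, 1984.

\bibitem[Kem78]{Ke}
G.~Kempf:
The Grothendieck--Cousin complex of an induced representation.
{\em Adv. Math.}, 29:310--396, 1978.

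\bibitem[Kna86]{Kn}
A.~W. Knapp:
{\em Representation theory of semisimple groups}.
Princeton Univ. Press, 1986.

\bibitem[KV95]{KV}
A.~W. Knapp and D.~A. Vogan:
{\em Cohomological induction and unitary representations}.
Princeton Univ. Press, 1995.

\bibitem[Kos61]{Ko}
B.~Kostant:
Lie algebra cohomology and the generalized Borel--Weil theorem.
{\em Ann. of Math.}, 74:329--387, 1961.

\bibitem[LN23]{LN}
A.~L\'opez Neumann:
Vanishing of the second $L^p$-cohomology group for most semisimple groups of rank at least 3.
arXiv:2302.09307.

\bibitem[Pan08]{Pa}
P.~Pansu:
Cohomologie $L^p$ et pincement.
{\em Comment. Math. Helv.}, 83:327--357, 2008.

\bibitem[Rum94]{Ru}
M.~Rumin:
Formes diff\'erentielles sur les vari\'et\'es de contact.
{\em J. Differential Geom.}, 39:281--330, 1994.

\bibitem[Ste24]{St}
M.~Stern:
$L_p$-cohomology and the geometry of $p$-harmonic forms.
Preprint, 2024.

\bibitem[Tay70]{Ta}
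J.~L. Taylor:
A joint spectrum for several commuting operators.
{\em J. Funct. Anal.}, 6:172--191, 1970.

\bibitem[Vog83]{Vo}
D.~A. Vogan:
Irreducible characters of semisimple Lie groups III.
{\em Invent. Math.}, 71:381--417, 1983.

\end{thebibliography}
\end{document}
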